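\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\CC}{\mathcal C}
\newcommand{\KK}{\mathcal K}
\newcommand{\Av}{\mathcal A}
\newcommand{\DD}{\mathsf D}
\newcommand{\bv}{\mathbf v}
\newcommand{\bm}{\mathbf m}
\newcommand{\eps}{\varepsilon}
\newcommand{\ls}{\lesssim}

\begin{document}
\title{Scattering without weights or symmetry for the defocusing semi-linear wave equation in two dimensional space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study large non-radial solutions of $\partial_t^2u-\Delta u=-|u|^{p-1}u$ in the plane. For every odd power above the conformal one, we prove scattering for all finite-energy data in $\dot H^{1/2}\times\dot H^{-1/2}$. For real $p>17$, the regularity $1/2$ can be replaced by any $\sigma<1-4/(p-11)$. If only the energy is finite, and $p\ge7$ is odd or $p>12$, the solution still approaches a free wave above every positive frequency. The proofs start from a polynomial bound on how often the potential energy can concentrate.
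\end{abstract}

\section{Introduction}
Our subject is the long time behaviour of real solutions to
\[
\left\{\begin{array}{ll}\partial_t^2u-\Delta u=-F(u),& (t,x)\in\R\times\R^2;\\ (u,u_t)|_{t=0}=(u_0,u_1),&\end{array}\right.\qquad (CP1)
\]
where $F(u)=|u|^{p-1}u$. With $G(u)=|u|^{p+1}/(p+1)$, the flow preserves
\[
E=\int_{\R^2}e\,dx,\qquad e=\tfrac12|\nabla u|^2+\tfrac12u_t^2+G(u).
\]

\subsection{Background}
Write $\HH^s=\dot H^s\times\dot H^{s-1}(\R^2)$. The rescaling $\lambda^{-2/(p-1)}u(t/\lambda,x/\lambda)$ preserves the equation and the norm of $\HH^{s_p}$, where $s_p=1-2/(p-1)$. All powers are energy sub-critical, and $p=5$ is conformal.

\paragraph{Local theory} Data in $(\dot H^1\cap L^{p+1})\times L^2$ give unique global solutions, with continuous dependence and finite speed of propagation; see Ginibre--Velo \cite{gv85}. The question is whether these solutions approach free waves.

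\paragraph{Previous results in higher dimensions} It is conjectured that all data in the critical space scatter. Dodson \cite{d3,d35} proved this for radial data in $\R^3$ with $3\le p<5$. Without symmetry, Dodson--Lawrie--Mendelson--Murphy \cite{dlmm} proved scattering for $3<p<5$ provided that the critical norm stays bounded. Scattering is also known for data in weighted spaces, see Yang \cite{yang}. For finite-energy data, Shen \cite{shen} obtained scattering outside light cones when $3\le d\le5$ and $1+6/d<p<1+4/(d-2)$.

\paragraph{Previous results in dimension 2} The large data theorems in the literature assume that
\[
E_\kappa=\int_{\R^2}(1+|x|^\kappa)e(0,x)\,dx<\infty
\]
for some $\kappa>0$. Glassey--Pecher \cite{gp}, Ginibre--Velo \cite{gv87} and Wei--Yang \cite{wy} need $\kappa=2$. The closest work to ours is that of Li--Shen--Wei \cite{lsw}. They proved scattering for $p>5$ and $\kappa>\frac{3p+5}{4p}$, and for radial data when $p>1+2\sqrt3$ and $\kappa=\frac4{p+1}$. For general finite-energy solutions with $p>3$ they showed that the potential energy and the inward energy tend to zero.

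\subsection{Motivation and main idea}
For the Schr\"odinger and Klein--Gordon equations with large powers, scattering in the plane holds in the energy space with no weight (Nakanishi \cite{nak}). We look for a comparable theorem for (CP1). Two tools are missing. No conserved quantity controls the low frequencies. Moreover the energy-momentum tensor is not positive (see Serre \cite{serre1}), so the usual derivation of an interaction Morawetz estimate \cite{ckstt} fails.

\paragraph{Notations} We put $\Box=\partial_t^2-\Delta$, $\partial=(\partial_t,\nabla)$, $u[t]=(u(t),u_t(t))$ and
\[
\alpha=(p-5)/2 .
\]
Frequencies $\lambda,\mu,\nu,N$ are dyadic. The Littlewood--Paley operator $P_{\le\mu}$ has a radial symbol equal to $1$ for $|\xi|\le\mu$ and to $0$ for $|\xi|\ge2\mu$, and $P_\mu=P_{\le\mu}-P_{\le\mu/2}$. Outside Section 5 we abbreviate $u_\mu=P_\mu u$, $u_{\le\mu}=P_{\le\mu}u$, and so on. A \emph{graph} is a surface $t=\gamma(x)$ with $\gamma$ $1$-Lipschitz.

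\paragraph{Morawetz estimates} Up to small errors, the function $\int|x-y|e(t,y)\,dy$ is convex along every causal line. This is the estimate of Morawetz \cite{mor} with a moving centre. The gradient of this function takes values in a bounded subset of $\R^3$, and it jumps at each concentration of potential energy. Counting the possible values of the gradient bounds the number of concentrations. The argument is modelled on Alexandrov's gradient map and on Serre's count of strong collisions of hard spheres \cite{serre2}.

\paragraph{Main idea} The rest of the proof has three parts.
\begin{itemize}
\item The energy flux through light cones makes the small values of $u$ a small potential for high frequency waves, for all time. The weighted estimate behind this is related to those of Ruiz--Vega \cite{rv} and Koh--Seo \cite{ks}.
\item The large values of $u$ are rare, by the count above. An induction on frequency, as in Dodson's long time Strichartz estimates \cite{dlts}, then bounds each frequency globally in time.
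\item To reach zero frequency we use the conformal energy of a part of the solution, in the spirit of Bourgain's splitting \cite{bour}, the $I$-method \cite{ckstt} and Dodson's radial work \cite{d3,d35}. For odd $p$ we repeat the induction after a conformal inversion, which turns distant parts of the data into high frequencies.
\end{itemize}

\subsection{Main Results}
\begin{theorem}\label{odd}
Let $p\ge7$ be odd and $(u_0,u_1)\in\HH^1\cap\HH^{1/2}$. Then $u\in L^{p+1}(\R\times\R^2)$, and there are free waves $u^\pm$ such that
\begin{equation}\label{scat}
\lim_{t\to\pm\infty}\|u[t]-u^\pm[t]\|_{\HH^s}=0
\end{equation}
for all $s\in[1/2,1]$.
\end{theorem}

\begin{theorem}\label{large}
Let $p>17$ be real, $\frac13<\sigma<1-\frac4{p-11}$ and $(u_0,u_1)\in\HH^1\cap\HH^\sigma$. Then there are free waves $u^\pm$ such that \eqref{scat} holds for all $s\in[\sigma,1]$.
\end{theorem}

\noindent Both rest on a theorem about arbitrary finite-energy solutions.

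\begin{theorem}\label{finite}
Let $p\ge7$ be odd, or let $p>12$ be real. Let $u$ be any finite-energy solution.
\begin{itemize}
\item[(a)] There are finite-energy free waves $u^\pm$ such that, for every $\nu>0$,
\[
\lim_{t\to\pm\infty}\|P_{>\nu}(u[t]-u^\pm[t])\|_{\HH^1}=0.
\]
\item[(b)] If $6\le q<\infty$ and $M\ge M(p,q)$, then for all $b>0$
\[
\iint_{|u|>b}|u|^q\,dx\,dt\le C(p,q,M,E)\,b^{-M}.
\]
\end{itemize}
\end{theorem}

\begin{remark}
The norms in these hypotheses are translation invariant, and $E_\kappa$ may be infinite for every $\kappa>0$. The convergence \eqref{scat} includes $s=s_p$. By Sobolev embedding, Theorem \ref{large} also covers the weights $\kappa>8/(p-11)$. This improves the non-radial exponent of \cite{lsw} for $p\ge21$.
\end{remark}

\begin{remark}
By Theorem \ref{finite}, a finite-energy solution can fail to scatter only by sending energy to zero frequency. We do not decide whether this happens for data of merely finite energy, and we do not reach $\sigma=s_p$.
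\end{remark}

\paragraph{The structure of this work} Section 2 contains linear estimates, and Section 3 the Morawetz inequality and the count. Theorems \ref{finite}, \ref{odd} and \ref{large} are proved in Sections 4, 5 and 6 respectively. The last two sections are independent of each other.

\section{Preliminary Results}
By scaling we assume $E\le1$ from now on, and by time reversal we prove scattering only as $t\to+\infty$. Identities are derived for smooth compactly supported data and extended by approximation. Put $\bm=-u_t\nabla u$ and $\Lambda=\frac12(u_t^2-|\nabla u|^2)-G$. Then $e=u_t^2-\Lambda$ and
\begin{equation}\label{laws}
e_t+\nabla\cdot\bm=0,\qquad \bm_t+\nabla\cdot(\nabla u\otimes\nabla u)+\nabla\Lambda=0,\qquad \Lambda=\tfrac14\Box(u^2)+\tfrac{p-1}2G.
\end{equation}
Since $|\bm|\le e-G$, the energy flux through any graph gives
\begin{equation}\label{flux}
\int_{\R^2}G(u(\gamma(x),x))\,dx\le1.
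\end{equation}

Call $(q,r)$ admissible if $2\le r<\infty$ and $2/q+1/r\le1/2$. The Strichartz estimates \cite{gv95} state that, for $s=1-1/q-2/r$,
\[
\|\psi[\cdot]\|_{L^\infty\HH^s}+\|\psi\|_{L^qL^r}\ls\|\psi[t_0]\|_{\HH^s}+\|\Box\psi\|_{L^1\dot H^{s-1}}.
\]
When $q=r=6$, the last norm may be replaced by $\|\Box\psi\|_{L^{6/5}_{t,x}}$.

For $p\ge7$ and $\frac2{p-1}\le\delta\le\frac23$ define
\begin{gather*}
\HH=\HH^1\cap\HH^{1-\delta},\qquad \mathcal Y_*=L^1(L^2\cap L^{2/(1+\delta)}),\\
\mathcal Y=L^pL^{2p}\cap L^pL^{2p/(1+\delta)}\cap L^{p-1}L^{2p-2}.
\end{gather*}
The Strichartz and Sobolev inequalities give
\begin{equation}\label{Y}
\|\psi[\cdot]\|_{L^\infty\HH}+\|\psi\|_{\mathcal Y}\ls\|\psi[t_0]\|_{\HH}+\|\Box\psi\|_{\mathcal Y_*},\qquad \||\psi|^p\|_{\mathcal Y_*}\ls\|\psi\|_{\mathcal Y}^p.
\end{equation}

\begin{lemma}\label{tail}
Let $u[0]\in\HH$ and $\eps>0$. There are $R>0$ and a solution $u^0$ such that $u=u^0$ for $|x|>R+|t|$ and $\|u^0[\cdot]\|_{L^\infty\HH}+\|u^0\|_{\mathcal Y}\le\eps$.
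\end{lemma}
\begin{proof}
Subtract from $u[0]$ a compactly supported approximation in $\HH$. Then use \eqref{Y}, a continuity argument and finite speed of propagation.
\end{proof}

\paragraph{Weighted norms} For functions on space-time set
\begin{gather*}
\|V\|_\CC=\sup_\gamma\|V(\gamma(x),x)\|_{L_x^{3/2}},\qquad \|h\|_X=\sup_{V\ge0,\ \|V\|_\CC\le1}\|V^{1/2}h\|_{L^2_{t,x}},\\
\|g\|_{X'}=\sup_{\|h\|_X\le1}\iint|gh|.
\end{gather*}
The first supremum is over all graphs. These norms are monotone in the absolute value and translation invariant, so convolution with a finite measure is bounded in each of them. By Cauchy--Schwarz,
\begin{equation}\label{mult}
\|Vh\|_{X'}\le\|V\|_\CC^{1/2}\|V^{1/2}h\|_{L^2}\le\|V\|_\CC\|h\|_X\qquad(V\ge0).
\end{equation}

\begin{lemma}\label{kato}
Let $T(t)=e^{\pm it|\nabla|}\varphi(|\nabla|/\mu)$ with $\varphi\in C_c^\infty(0,\infty)$. Let $\chi$ be $1$ or the indicator of a half line, and $\mathcal Tg(t)=\int\chi(t-t')T(t-t')g(t')\,dt'$. If $V,V'\ge0$ and $\|V\|_\CC,\|V'\|_\CC\le1$, then
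\[
\|V^{1/2}\mathcal TV'^{1/2}\|_{L^2\to L^2}\ls\mu^{1/3}.
\]
\end{lemma}
\begin{proof}
By stationary phase, the kernel of $T(t)$ is bounded by
\[
C\mu^2(1+\mu|t|)^{-1/2}\big(1+\mu\big||t|-|x|\big|\big)^{-2}.
\]
Let $A,A'$ be sets whose intersections with each graph have $dx$-measure at most $m,m'$. Split $1_A\mathcal T1_{A'}$ into a near part $|t-t'|\le\tau$ and a far part. We integrate the kernel over translates of a light cone and apply Schur's test. This bounds the far part by $C\mu^{1/2}\tau^{-1/2}(mm')^{1/2}$. The near part is bounded by $C\tau$. The choice $A=A'$, $\tau=(\mu m^2)^{1/3}$ and a $TT^*$ argument give
\[
\|1_AT(t)h\|_{L^2_{t,x}}\ls\mu^{1/6}m^{1/3}\|h\|_{L^2}.
\]
Now let $m'\le m$. Apply the dual of this inequality for $A'$ at each $t$, to the restriction of $g$ to $|t'-t|\le\tau$. It bounds the near part by $C\tau^{1/2}\mu^{1/6}m'^{1/3}$. With $\tau=\mu^{1/3}m^{1/2}m'^{1/6}$ we get
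\[
\|1_A\mathcal T1_{A'}\|_{L^2\to L^2}\ls\mu^{1/3}(mm')^{1/3}(m'/m)^{1/12}.
\]
The case $m\le m'$ follows by taking adjoints.

We finish by an off-diagonal summation as in Keel--Tao \cite{kt}. The set $\{2^j<V\le2^{j+1}\}$ has $m\le2^{-3j/2}$. Hence the $(j,j')$ block of $V^{1/2}\mathcal TV'^{1/2}$ has norm $\ls\mu^{1/3}2^{-|j-j'|/8}$. The level sets are disjoint, so Schur's test in $(j,j')$ applies.
\end{proof}

Define $\|\psi\|_{S_\mu}=\mu^{-1/6}\|\partial\psi\|_X+\sum\mu^{1/q+2/r-1}\|\partial\psi\|_{L^qL^r}$. The sum is over any fixed finite set of admissible pairs containing $(\infty,2)$ and $(6,6)$. In particular
\begin{equation}\label{Snorm}
\mu^{5/6}\|\psi_\mu\|_X+\mu^{1/q+2/r}\|\psi_\mu\|_{L^qL^r}\ls\|\psi_\mu\|_{S_\mu}.
\end{equation}

\begin{corollary}\label{lin}
If $\Box\psi=g_1+g_2+g_3$ on a time interval containing $t_0$, then on this interval
\[
\|\psi_\mu\|_{S_\mu}\ls\|\psi_\mu[t_0]\|_{\HH^1}+\|P_\mu g_1\|_{L^1L^2}+\mu^{1/6}\|P_\mu g_2\|_{X'}+\mu^{1/2}\|P_\mu g_3\|_{L^{6/5}}.
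\]
\end{corollary}
\begin{proof}
Lemma \ref{kato} gives $\|T(t)h\|_X\ls\mu^{1/6}\|h\|_2$. Compose this with a dual Strichartz estimate and apply the Christ--Kiselev lemma \cite{ck} for each fixed weight, which is allowed because $q'<2$. We obtain $\|\mathcal Tg\|_X\ls\mu^{7/6-1/q-2/r}\|g\|_{L^{q'}L^{r'}}$. Together with the Strichartz estimates this handles the data, $g_1$ and $g_3$. The bounds for $g_2$ are dual to this inequality and to Lemma \ref{kato}.
\end{proof}

\section{Morawetz Estimates along Causal Lines}
In this section $p>1$ is arbitrary.

\subsection{Morawetz inequality}
Given $0<\eps\le1$, put $\rho=\eps^{-(p+3)/2}$, $L=\eps\rho$ and $n(y)=y/\sqrt{|y|^2+L^2}$. Define
\[
\mathbf g(t,x)=\Big(\int n(y-x)\cdot\bm(t,y)\,dy,\ -\int n(y-x)e(t,y)\,dy\Big)\in[-1,1]^3 .
\]

\begin{lemma}\label{mono}
Let $t_2-t_1\ge\rho$ and $x_2-x_1=(t_2-t_1)\bv$ with $|\bv|\le1$. Then
\[
\big(\mathbf g(t_2,x_2)-\mathbf g(t_1,x_1)\big)\cdot(1,\bv)\ge c\int_{B(x_1,L)}G(u(t_1))\,dx-C\eps,
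\]
where $c,C>0$ depend only on $p$.
\end{lemma}
\begin{proof}
Let
\[
s(t)=\rho+\frac{(t-t_1)(t_2-t)}{t_2-t_1},\qquad \ell=s^{\frac{p+1}{p+3}},\qquad \Psi=\sqrt{|x-x_1-(t-t_1)\bv|^2+\ell^2}.
\]
Then $s\sim\rho+\min(t-t_1,t_2-t)$, $\ell(t_1)=\ell(t_2)=L$, $|\ell'|\le\eps$ and $|\ell^{(j)}|\ls\ell s^{-j}$. It follows that
\begin{equation}\label{ell}
\int_{t_1}^{t_2}\Big(|\ell''|+\frac{\ell'^2}\ell+\ell^{-1-\frac4{p+1}}\Big)dt\ls\rho^{-\frac2{p+3}}=\eps .
\end{equation}
The quantity $\mathcal I(t)=\int(\Psi_te+\nabla\Psi\cdot\bm)\,dx$ equals $\mathbf g(t_j,x_j)\cdot(1,\bv)+O(\eps)$ at $t=t_j$. By \eqref{laws},
\[
\mathcal I'=\int\big(\partial^2\Psi(\mathbf z,\mathbf z)+(\Delta\Psi-\Psi_{tt})\Lambda\big)\,dx,\qquad \mathbf z=(-u_t,\nabla u).
\]
Put $Y=\nabla u+\bv u_t$. Since $\Psi$ is the Euclidean norm of a vector in $\R^3$, differentiation gives
\begin{gather*}
\partial^2\Psi(\mathbf z,\mathbf z)\ge\frac{\ell^2}{2\Psi^3}|Y|^2-\frac{\ell'^2+\ell|\ell''|}\Psi u_t^2,\\
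\Delta\Psi-\Psi_{tt}=\psi-\frac{\ell'^2+\ell\ell''}\Psi,\qquad \psi=\frac{1-|\bv|^2+\ell^2/\Psi^2+\Psi_t^2}\Psi\ge\frac{\ell^2}{\Psi^3}.
\end{gather*}
In the term $\psi\Lambda$ we use the last identity of \eqref{laws} and move $\Box$ onto $\psi$. We have $|\psi|\ls\Psi^{-1}$, $|\partial\psi|\ls\Psi^{-2}$ and $|\partial^2\psi|\ls\ell^{-1}\Psi^{-2}$, while H\"older's inequality gives $\int u^2\Psi^{-2}dx\ls\ell^{-4/(p+1)}$. By \eqref{ell} and $L^{-2/(p+1)}=\eps$, we get $\iint\psi\,\Box(u^2)=O(\eps)$, boundary terms included. Therefore
\begin{equation}\label{gain}
\mathcal I(t_2)-\mathcal I(t_1)+C\eps\ge\frac cL\int_{t_1}^{t_1+L}\int_{B(x_1,3L)}(|Y|^2+G)\,dx\,dt.
\end{equation}

It remains to bound the right side from below. Write $\bv=(1-\beta)\omega$ with $|\omega|=1$ and $0\le\beta\le1$. The conserved density
\[
e-\omega\cdot\bm=\tfrac12|\nabla u+\omega u_t|^2+G
\]
dominates the length of its current. Hence its integral over $B(x_1,2L)$ is at least $\int_{B(x_1,L)}G(u(t_1))$ for $t_1\le t\le t_1+L$. Next,
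\[
\beta(u_t^2-|\nabla u|^2)=\beta\big((1-|\bv|^2)u_t^2+2u_t\bv\cdot Y-|Y|^2\big)\ge\tfrac12\beta^2u_t^2-3|Y|^2,
\]
and so
\[
e-\omega\cdot\bm\le|Y|^2+\beta^2u_t^2+G\le C(|Y|^2+G)+\beta\,\Box(u^2).
\]
Integrate this against a cut-off at scale $L$ which is supported in the region of \eqref{gain} and equals $1$ on $[t_1+L/3,t_1+2L/3]\times B(x_1,2L)$. The term $\Box(u^2)$ contributes $O(L^{1-4/(p+1)})=O(L\eps^2)$. The lemma follows.
\end{proof}

\subsection{Counting concentrations}
\begin{proposition}\label{count}
Let $0<\eta\le1$ and $R=\eta^{-(p-1)/2}$. The set of times $t$ at which $\int_{B(x,R)}G(u(t))\ge\eta$ for some $x$ is covered by $O(\eta^{-4})$ intervals of length $O(\eta^{-(p+3)/2})$. In particular its measure is $O(\eta^{-(p+11)/2})$.
\end{proposition}
\begin{proof}
Take $\eps=c_0\eta$ with $c_0$ small, so that $R\le\eps L$. Consider points $z_j=(t_j,x_j)$ with the stated property whose times are $\rho$-separated. It suffices to show that there are $O(\eta^{-4})$ of them.

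Suppose that $t_i<t_j$ and $|x_i-x_j|\le t_j-t_i+2R$. Moving $x_j$ by at most $2R$ makes the pair causal and changes $\mathbf g(z_j)$ by $O(R/L)=O(\eps)$. For small $c_0$, Lemma \ref{mono} then gives $|\mathbf g(z_i)-\mathbf g(z_j)|\ge c\eta/2$.

Divide $[-1,1]^3$ into $O(\eta^{-3})$ cubes of diameter less than $c\eta/2$. Points whose images lie in one cube satisfy $|x_i-x_j|>|t_i-t_j|+2R$. Their discs $\{t_j\}\times B(x_j,R)$ are therefore disjoint subsets of a single graph. By \eqref{flux} there are at most $1/\eta$ of them.
\end{proof}

\section{Scattering of High Frequencies}
Here $p$ is as in Theorem \ref{finite}. Let $\psi_\lambda=\lambda^2(1+\lambda|x|)^{-3}$ and
\[
U_\lambda=\psi_\lambda*|u|,\qquad W_\lambda=\psi_\lambda*|u_\lambda|,\qquad x_\lambda=\|u_\lambda\|_{S_\lambda}.
\]
The energy bound, \eqref{flux} and \eqref{Snorm} give
\begin{equation}\label{UW}
\begin{gathered}
\|U_\lambda\|_\infty\ls\lambda^{\frac2{p+1}},\qquad \sup_\gamma\int U_\lambda(\gamma(x),x)^{p+1}dx\ls1,\\
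\|W_\lambda\|_{L^\infty L^2}\ls\lambda^{-1},\qquad \|W_\lambda\|_X\ls\lambda^{-5/6}x_\lambda .
\end{gathered}
\end{equation}
Since $\frac32(p-1)=p+1+\alpha$, we deduce from \eqref{mult} that for every $b>0$
\begin{equation}\label{smallamp}
\lambda^{1/6}\|\min(U_\lambda,b)^{p-2}U_\lambda W_\lambda\|_{X'}\ls(b^\alpha/\lambda)^{2/3}x_\lambda .
\end{equation}

For use in Section 6 we allow a truncated nonlinearity. Let $\chi$ be smooth and non-increasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $F_a(z)=\chi(|z|/a)F(z)$ and $F_\infty=F$. Following Bony \cite{bony}, write
\[
F_a(u)=\sum_\lambda\Phi_\lambda,\qquad \Phi_\lambda=F_a(u_{\le\lambda})-F_a(u_{\le\lambda/2}).
\]

\begin{lemma}\label{para}
For integers $0\le m<p-1$, and for all integers $m\ge0$ if $p$ is odd and $a=\infty$,
\[
\|P_\mu\Phi_\lambda\|_{X'}\ls\min\{1,(\lambda/\mu)^m\}\,\|\min(U_\lambda,a)^{p-1-m}U_\lambda^mW_\lambda\|_{X'} .
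\]
\end{lemma}
\begin{proof}
We have $\Phi_\lambda=u_\lambda\int_0^1F_a'(u_{\le\lambda/2}+su_\lambda)\,ds$. Use the bounds $|\nabla^ju_{\le\lambda}|\ls\lambda^jU_\lambda$, $|\nabla^ju_\lambda|\ls\lambda^j\min(U_\lambda,W_\lambda)$ and $|F_a^{(j)}(z)|\ls\min(|z|,a)^{p-j}$. They give
\[
|\Phi_\lambda|+\lambda^{-m}|\nabla^m\Phi_\lambda|\ls\min(U_\lambda,a)^{p-1-m}U_\lambda^mW_\lambda.
\]
Finally, $\mu^mP_\mu\Phi_\lambda$ is a sum of convolutions of the components of $\nabla^m\Phi_\lambda$ with kernels bounded in $L^1$.
\end{proof}

\begin{proposition}\label{long}
Let $C_0=\frac{3(p+11)}{p-5}$ and $d_\lambda=\lambda^{1/6}\|U_\lambda^{p-1}W_\lambda\|_{X'}$. On $\R\times\R^2$,
\[
x_\lambda+d_\lambda\ls1+\lambda^{-C_0}.
\]
\end{proposition}
\begin{proof}
We work on a bounded time interval, where $\sup_\lambda x_\lambda<\infty$ because $F(u)\in L^1L^2$. Choose $m>C_0+1/6$ allowed in Lemma \ref{para}; for $p>12$ we may take $m=11$. By Corollary \ref{lin},
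\begin{equation}\label{rec}
x_\mu\ls1+\mu^{1/6}\|P_\mu F(u)\|_{X'}\ls1+\sum_\lambda(\mu/\lambda)^{1/6}\min\{1,(\lambda/\mu)^m\}d_\lambda .
\end{equation}
Define $b$ by $b^\alpha=c_1\lambda$, with $c_1$ small. By \eqref{smallamp}, the set $U_\lambda\le b$ contributes $O(c_1^{2/3}x_\lambda)$ to $d_\lambda$.

By \eqref{UW}, the set $U_\lambda>b$ is empty unless $\lambda\ls_{c_1}1$. If $U_\lambda(t,x)>b$, H\"older's inequality gives a disc of radius $1/\lambda$ on which $\int G(u(t))\gtrsim b^{p+1}\lambda^{-2}$. We may thus apply Proposition \ref{count} with $\eta$ a small multiple of $\lambda^{12/(p-5)}$; note that $1/\lambda\le\eta^{-(p-1)/2}$. These times have measure $\ls_{c_1}\lambda^{-2C_0}$. By the first inequality of \eqref{mult} and by \eqref{UW}, the contribution to $d_\lambda$ is
\[
\ls_{c_1}\lambda^{1/6}\|U_\lambda\|_\infty^{\frac\alpha3+\frac{p-1}2}\lambda^{-C_0}\lambda^{-1}\ls\lambda^{\frac{4p-8}{3(p+1)}-\frac56-C_0}\ls_{c_1}\lambda^{-C_0},
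\]
because $p\ge7$. So $d_\lambda\le Cc_1^{2/3}x_\lambda+C(c_1)\lambda^{-C_0}$. The kernel in \eqref{rec} is bounded on sequences of size $O(1+\lambda^{-C_0})$. For small $c_1$ we absorb the first term, and the resulting bound does not depend on the interval.
\end{proof}

\paragraph{Proof of Theorem \ref{finite}} Each $U_\lambda^{(p-1)/2}W_\lambda$ belongs to $L^2(\R\times\R^2)$. By \eqref{mult}, the quantity $d_\lambda$ computed on $[T,\infty)$ therefore tends to zero as $T\to\infty$. Taking $b=\|U_\lambda\|_\infty$ in \eqref{smallamp} shows that $d_\lambda\ls\lambda^{-4/(p+1)}$ for $\lambda\ge1$. Lemma \ref{para} and dominated convergence now give
\[
\lim_{T\to\infty}\sum_{\mu>\nu}\mu^{1/6}\|1_{t>T}P_\mu F(u)\|_{X'}=0.
\]
Let $\mathbf S(t)$ be the free propagator. By Corollary \ref{lin}, $P_{>\nu}\mathbf S(-t)u[t]$ converges in $\HH^1$ for every $\nu$. The bounded family $\mathbf S(-t)u[t]$ thus has a weak limit $u^+[0]$, and (a) follows.

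For $b\le1$ choose $\nu\sim b^{(p+1)/2}$ with $\|u_{\le\nu}\|_\infty\le b/2$. Then $|u|\le2|u_{>\nu}|$ where $|u|>b$, and $\|u_{>\nu}\|_{L^q_{t,x}}\ls\nu^{-C_0-3/q}$ by \eqref{Snorm}. This is (b) for $b\le1$. For $b\ge1$ use the finiteness of $\iint_{|u|>1}|u|^{q+M}$. \qed

\section{Scattering Theory for Odd Powers}
In this section we prove Theorem \ref{odd}. Now $\alpha$ is a positive integer.

\subsection{The inverted equation}
For every $C$ we have
\begin{equation}\label{ext}
u\in(L^{p+1}\cap L^{6p/5})(\{0<t<|x|+C\}).
\end{equation}
For $|x|>t+R$ this follows from Lemma \ref{tail} with $\delta=1/2$ and the Strichartz estimates. On the remaining shell it follows from \eqref{flux} and Theorem \ref{finite}(b).

Write $z=(t,x)$ and $\Omega(z)=t^2-|x|^2$. The inversion $Iz=-z/\Omega(z)$ maps $\KK=\{t<-|x|\}$ onto $\{t>|x|\}$. It preserves the causal order and has Jacobian $\Omega^{-3}$. On $\KK$ put
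\[
\phi=\Omega^{-1/2}u\circ I,\qquad \tilde u=|u\circ I|=\Omega^{1/2}|\phi|,\qquad f(\phi)=\Omega^\alpha\phi^p,\qquad V=\Omega^\alpha\phi^{p-1}.
\]
The integrals of $\Omega^\alpha\phi^{p+1}$, $|f(\phi)|^{6/5}$ and $V^{3/2}$ over a set equal those of $|u|^{p+1}$, $|u|^{6p/5}$ and $|u|^{3(p-1)/2}$ over its image. By Theorem \ref{finite}(b) there is an integer $M\ge3$ such that, for all $b>0$,
\begin{equation}\label{level}
\|1_{\tilde u>b}f(\phi)\|_{L^{6/5}}\ls b^{-\alpha M},\qquad \|1_{\tilde u>b}V\|_{L^{3/2}}\ls_b1 .
\end{equation}
Let $\mathbf E=(2\pi)^{-1}\Omega^{-1/2}1_{t>|x|}$ be the retarded fundamental solution.

\begin{lemma}\label{inv}
There is a free wave $\phi_L$ with data in $\HH^{1/2}$ such that $\phi=\phi_L-\mathbf E*(1_\KK f(\phi))$ on $\KK$.
\end{lemma}
\begin{proof}
The source $1_{0<t<|x|}F(u)$ is in $L^{6/5}$, and its advanced solution vanishes in $\{t>|x|\}$. In that cone its retarded solution therefore agrees with a free wave with data in $\HH^{1/2}$. So $u=u_L-\mathbf E*(1_{t>|x|}F(u))$ there, where $u_L$ is such a free wave. The Duhamel term transforms as claimed because $\Omega(Iz-Iz')=\Omega(z-z')/(\Omega(z)\Omega(z'))$.

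For $u_L$ we need the classical conformal invariance of $\HH^{1/2}$, whose proof we recall. For $\eta$ in the open forward cone, consider the positive frequency waves
\[
h_\eta(z)=\frac1{2\pi}\int e^{-|\xi|(\eta^0+it)+\xi\cdot(\eta'+ix)}\frac{d\xi}{|\xi|}=\Omega(\eta+iz)^{-1/2}.
\]
By uniqueness of the Laplace transform, their span is dense among positive frequency waves in $\HH^{1/2}$. Their inner products are constant multiples of $\Omega(\eta_1+\eta_2)^{-1/2}$. With $\eta^*=\eta/\Omega(\eta)$, we have on $\KK$
\[
\Omega^{-1/2}h_\eta\circ I=\pm i\,\Omega(\eta)^{-1/2}h_{\eta^*},
\]
with a fixed sign. This map preserves inner products, since $\Omega(\eta_1^*+\eta_2^*)=\Omega(\eta_1+\eta_2)/(\Omega(\eta_1)\Omega(\eta_2))$. We pass to the limit in $L^6$, whose norm is preserved by the transformation, and treat negative frequencies by conjugation.
\end{proof}

For $-1\le t_1<0$ let $D=\KK\cap\{t\le t_1\}$. This set contains the past of each of its points, and its image lies in $\{t-|x|\le1/|t_1|\}$. By \eqref{ext} and Lemma \ref{inv},
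\begin{equation}\label{apriori}
f(\phi)\in L^{6/5}(D),\qquad \phi\in L^6(D),\qquad \Omega^\alpha\phi^{p+1}\in L^1(D).
\end{equation}
We shall bound the last integral uniformly in $t_1$. Norms are now taken over $D$, and constants do not depend on $t_1$.

\subsection{Smoothing from the past}
Fix the integers $J=M+3$, $n=pJ+2\alpha$ and $k=n+J$. Let $\varrho$ be a smooth probability density supported in $\{1\le h^0\le2,\ |h'|\le1/2\}$, and define
\begin{gather*}
\DD_\nu g(z)=g(z)-\int\varrho(h)g(z-h/\nu)\,dh,\qquad \Pi_\nu=1-\DD_\nu^k,\\
v_\nu=\Pi_\nu\phi,\qquad w_\nu=\phi-v_\nu=\DD_\nu^k\phi .
\end{gather*}
These operators only use values in the past. The kernel of $\Pi_\nu$ is smooth and supported where $1\le\nu h^0\le2k$ and $|h'|\le h^0/2$.

The letter $\Av$ denotes convolution with some positive measure of mass $O(1)$ supported in $|h|\le20k/\nu$, applied to functions extended by zero outside $D$. Thus $|\DD_\nu^jg|\ls\nu^{-j}\Av|\partial^jg|$ for $j\le k$. The same holds for the adjoint when $g$ has compact support in the interior of $D$.

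Put $\|h\|_{Z_\nu}=\|h\|_{L^6}+\nu^{1/3}\|h\|_X$. If $\psi=\psi_L+\mathbf E*(g_2+g_3)$ with $\psi_L$ free, then
\begin{equation}\label{Zlin}
\|\DD_\nu\psi\|_{Z_\nu}\ls\|\psi_L[0]\|_{\HH^{1/2}}+\nu^{-1/3}\|g_2\|_{X'}+\|g_3\|_{L^{6/5}} .
\end{equation}
Indeed, the $L^6$ bound for $\psi_L$ and $g_3$ is the Strichartz estimate. In the other cases we apply Corollary \ref{lin} to $P_\mu\psi$, where $\DD_\nu$ gains $\min(1,\mu/\nu)$, and sum the geometric series in $\mu$. By density, $o_\nu:=\|\DD_\nu^k\phi_L\|_{Z_\nu}$ is bounded and tends to zero as $\nu\to\infty$.

Let $\Omega_\nu=\Omega+|t|/\nu+\nu^{-2}$. Its values at points of $\KK$ at distance $O(1/\nu)$ are comparable. Also $\Omega(z-h)\sim\Omega_\nu(z)$ on the support of the kernel of $\Pi_\nu$, and $|\partial^j\Omega^\alpha|\ls\nu^j\Omega_\nu^\alpha$. In this section we set, on $D$,
\[
a_\nu(z)=\nu^3\int_{D\cap B(z,100k/\nu)}\tilde u,\qquad U_\nu=\Omega_\nu^{-1/2}a_\nu,\qquad V_\nu=\Omega_\nu^\alpha U_\nu^{p-1}.
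\]
Then
\begin{equation}\label{dom}
|\partial^jv_\nu(z')|\ls_j\nu^jU_\nu(z)\qquad\text{if }z,z'\in D,\ |z-z'|\le50k/\nu .
\end{equation}

Define $Y_\nu=\sum_{j=J}^{k+1}\nu^{-j}|\partial^jv_\nu|$ and $x_\nu=\|w_\nu\|_{Z_\nu}$. We have $v_\lambda-v_{\lambda/2}=\Pi_\lambda w_{\lambda/2}-\Pi_{\lambda/2}w_\lambda$, and $\partial^jv_\lambda\to0$ as $\lambda\to0$. Summing over $\lambda\le\nu$ gives
\begin{equation}\label{Ybound}
\|Y_\nu\|_{Z_\nu}+x_\nu\ls\sum_{\lambda\le\nu}(\lambda/\nu)^{J-1}x_\lambda .
\end{equation}

The polynomial $\Omega^\alpha$ has degree $2\alpha$. If $\Omega^\alpha v_\nu^p$ is differentiated $j$ times with $n\le j\le k$, then in each non-zero term some factor $v_\nu$ receives at least $J$ derivatives. Hence $|\partial^jf(v_\nu)|\ls\nu^jV_\nu Y_\nu$. Put $H_\nu=|w_\nu|+Y_\nu$. Separating the cases $|\phi|>U_\nu$ and $|\phi|\le U_\nu$, we obtain for these $j$
\begin{equation}\label{source}
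|f(\phi)-f(v_\nu)|+\nu^{-j}|\partial^jf(v_\nu)|\ls V\min(H_\nu,|\phi|)+V_\nu\min(H_\nu,U_\nu).
\end{equation}

\subsection{The bootstrap and the high frequencies}
We choose $\eps$ small and then $N$ large. Below, $o(1)$ refers to $N\to\infty$ and is uniform in $t_1$. Let
\[
\mathcal M=\sup_\gamma\iint_{D\cap\{|t-\gamma(x)|\le1/N\}}\Omega^\alpha\phi^{p+1}.
\]
The bootstrap hypothesis is
\begin{equation}\label{boot}
\mathcal M+\|w_N\|_{L^6}\le\eps .
\end{equation}
By \eqref{apriori}, the left side is continuous in $t_1$, and it is $o(1)$ when $t_1=-1$. We shall improve $\eps$ to $C\eps^3$.

Let $\nu\le N$ and $b>0$. Since $\Omega\ls\Omega_\nu$ on the ball defining $a_\nu$, Jensen's inequality bounds $\Omega_\nu^\alpha U_\nu^{p+1}=\Omega_\nu^{-3}a_\nu^{p+1}$ by a multiple of the mean of $1_D\Omega^\alpha\phi^{p+1}$ over that ball. Its integral over any graph is therefore $O(\eps N)$. Also $V_\nu^{3/2}=a_\nu^\alpha\Omega_\nu^\alpha U_\nu^{p+1}$. On the set $\tilde u\le b$ we have
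\[
V^{3/2}\ls b^\alpha\Omega_N^\alpha U_N^{p+1}\ \text{ if }|\phi|\le2|v_N|,\qquad V\ls b^{2\alpha}w_N^4\ \text{ otherwise}.
\]
Consequently
\begin{equation}\label{pot}
1_{\tilde u\le b}V+1_{a_\nu\le b}V_\nu=V'+V'',\quad \|V'\|_\CC\ls(b^\alpha\eps N)^{2/3},\quad\|V''\|_{L^{3/2}}\ls b^{2\alpha}\eps^4 .
\end{equation}
Where $a_\nu>b$, the values $\tilde u\le cb$ contribute at most half of $a_\nu$. Jensen's inequality and \eqref{level} then give
\begin{equation}\label{level2}
\|1_{a_\nu>b}V_\nu U_\nu\|_{L^{6/5}}\ls b^{-\alpha M},\qquad\|1_{a_\nu>1}V_\nu\|_{L^{3/2}}\ls1 .
\end{equation}

By Lemma \ref{inv} and causality, $w_\nu=\DD_\nu^k\phi_L-\DD_\nu\mathbf E*(1_D\DD_\nu^{k-1}f(\phi))$ on $D$. The source is bounded by $\Av$ applied to the right side of \eqref{source}. We put its large amplitude part in $L^{6/5}$ by \eqref{level} and \eqref{level2}, and use \eqref{pot} for the rest. Then \eqref{Zlin} and \eqref{Ybound} yield
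\[
x_\nu\ls o_\nu+b^{-\alpha M}+\big[(b^\alpha\eps N/\nu)^{2/3}+b^{2\alpha}\eps^4\big]\sum_{\lambda\le\nu}(\lambda/\nu)^{J-1}x_\lambda .
\]
Choose $b^\alpha=c_2\nu/(\eps N)$, so that the bracket is $O(c_2^{2/3})$. Multiply by $(\nu/N)^{J-2}$ and sum over $\nu\le N$. The sum is finite, since $\sup_\nu x_\nu<\infty$ by \eqref{apriori} and \eqref{Zlin}. For a fixed small $c_2$ the last term is absorbed. As $J-2=M+1$, we get
\begin{equation}\label{hi}
\|w_N\|_{Z_N}+\|Y_N\|_{Z_N}\ls\sum_{\nu\le N}(\nu/N)^{J-2}x_\nu\ls o(1)+\eps^M\ls\eps^3 .
\end{equation}

\subsection{The energy of the low frequencies}
We drop the index $N$ from $v,w,U,Y,H,\DD,\Pi$ and put $\mathcal V=V+V_N$. Call $h$ \emph{small} if $\|h\|_{Z_N}\ls\eps^3$. By \eqref{hi}, the functions $w$, $Y$ and $w'=\DD^J\phi=\DD^Jw+\DD^Jv$ are small, and so are the averages of their absolute values. Taking $b=1$ in \eqref{level}, \eqref{pot} and \eqref{level2} gives
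\begin{equation}\label{quad}
\iint\mathcal Vh^2\ls\|h\|_{Z_N}^2 .
\end{equation}

The smooth function $v$ solves
\[
\Box v+f(v)=\mathcal N,\qquad\mathcal N=\DD^kf(v)-\Pi[f(\phi)-f(v)].
\]
We first find $t_0\in[-2,-1]$ at which its energy in $\KK$ is $o(N)$. The potential part is $O(1)$ for some such $t_0$, by Jensen's inequality and \eqref{apriori} for $t_1=-1$. On $\KK\cap\{t\le-1\}$ the function $\phi$ agrees with some $\psi$ with $\psi[\cdot]\in C(\R;\HH^{1/2})$. For any fixed small $\vartheta$,
\begin{align*}
\|\partial\Pi\psi(t_0)\|_2&\ls\sup_{-3\le t\le-1}\big(\|\partial P_{\le\vartheta N}\psi\|_2+N\|P_{>\vartheta N}\psi\|_2\big)\\
&\ls_\psi N^{1/2}\big(\vartheta^{1/2}+\vartheta^{-1/2}o(1)\big).
\end{align*}
So the kinetic part is $o(N)$ too.

Given a graph, let $\mathcal R=\{t_0<t<\min(\gamma(x),t_1,-|x|)\}$. Since $\partial_t\Omega^\alpha\le0$ on $\KK$, the energy identity on $\mathcal R$ gives
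\begin{equation}\label{energy}
\int_{\{t=\gamma(x)\}\cap D\cap\{t>t_0\}}\Omega^\alpha v^{p+1}dx\ls o(N)+\Big|\iint_{\mathcal R}\mathcal Nv_t\Big| .
\end{equation}

\begin{lemma}\label{comm}
We have $|\iint_{\mathcal R}\mathcal Nv_t|\ls N\eps^3$.
\end{lemma}
\begin{proof}
Let $\mathcal L$ be the part of $D$ within distance $100k/N$ of $\partial\mathcal R$. This boundary lies in two graphs, so $\iint_{\mathcal L}\mathcal VU^2\ls\mathcal M\le\eps$ by the inequalities of Young and Jensen. Together with \eqref{quad}, this shows that for small $h_1,h_2\ge0$
\begin{equation}\label{model}
\iint\mathcal Vh_1(h_2+1_{\mathcal L}U)\ls\eps^3 .
\end{equation}
We bound each term by $N$ times an integral of this form.

Choose $\zeta\in C_c^\infty(\mathcal R)$, equal to $1$ at distance more than $3/N$ from $\partial\mathcal R$, with $|\partial^j\zeta|\ls N^j$. By \eqref{source}, $|\mathcal N|\ls\Av(\mathcal VH)$. Moving the average and using \eqref{dom},
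\[
\iint(1_{\mathcal R}-\zeta)|\mathcal Nv_t|\ls N\iint_{\mathcal L}\mathcal VHU .
\]
Derivatives of $\zeta$ are supported near $\partial\mathcal R$, so \eqref{dom} also gives
\begin{equation}\label{test}
\Av|\partial^j(\zeta v_t)|\ls N^{j+1}(\Av Y+1_{\mathcal L}U),\qquad J\le j\le k .
\end{equation}
In the first part of $\mathcal N$ we write $\DD^k=\DD^J\DD^n$ and move $\DD^J$ to the other factor:
\[
\Big|\iint\DD^kf(v)\,\zeta v_t\Big|\ls N\iint\mathcal VY(\Av Y+1_{\mathcal L}U).
\]

The second part of $\mathcal N$ contributes $-\iint[f(\phi)-f(v)]\Theta$, where $\Theta=\Pi^*(\zeta v_t)$. The function $\Theta$ is smooth and compactly supported in the interior of $D$. It satisfies $|\partial^j\Theta|\ls N^{j+1}U$ for $j\le k$, and also the bound in \eqref{test} for $J\le j\le k$. Expand
\[
f(\phi)-f(v)=p\Omega^\alpha v^{p-1}w+O\big(\Omega^\alpha(|\phi|+U)^{p-2}w^2\big).
\]
The remainder contributes $O(N\iint\mathcal Vw^2)$. In the linear term write $w=\DD^nw'$ and move $\DD^n$. One of the $p$ factors of $v^{p-1}\Theta$ then receives at least $J$ derivatives. This term is therefore
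\[
\ls N^{-n}\iint|\partial^n(\Omega^\alpha v^{p-1}\Theta)|\,\Av|w'|\ls N\iint\mathcal V\,\Av|w'|\,(Y+\Av Y+1_{\mathcal L}U).
\]
Now apply \eqref{model}.
\end{proof}

\paragraph{Proof of Theorem \ref{odd}} We have $\Omega^\alpha\phi^{p+1}\ls\Omega^\alpha v^{p+1}+Vw^2$. Integrate \eqref{energy} over the vertical translates of $\gamma$ by at most $1/N$, and use Lemma \ref{comm} and \eqref{quad}. The region $t\le-1$ contributes $o(1)$ to $\mathcal M$, so $\mathcal M\ls o(1)+\eps^3$. With \eqref{hi}, this improves \eqref{boot}. Hence \eqref{boot} holds for all $t_1<0$, with one value of $N$.

Covering $-1\le t<0$ by $O(N)$ horizontal slabs, we find that $\Omega^\alpha\phi^{p+1}\in L^1(\KK)$. With \eqref{ext}, this means that $u\in L^{p+1}((0,\infty)\times\R^2)$. By Theorem \ref{finite}(b), $F(u)\in L^{6/5}$ there, so $u$ scatters in $\HH^{1/2}$. Theorem \ref{finite}(a) upgrades the convergence to $\HH^1$, and interpolation gives the other values of $s$. \qed

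\section{Scattering Theory for Large Powers}
In this section we prove Theorem \ref{large}, using the notation of Section 4. Put $\delta=1-\sigma$, $r=2/\delta$ and $\theta=2/(p-11)$. Since $\alpha-3>2/\delta$, we can fix $\beta>2$ with
\begin{equation}\label{beta}
\alpha-\beta/\delta\ge3\beta/2 .
\end{equation}
It follows that $\theta\beta<\delta$ and $p+1-r\ge2\beta$. Implicit constants depend only on $p$ and $\sigma$.

Choose a large integer $j_0$, then $\eps\ll2^{-j_0}$, then $u^0$ and $R$ from Lemma \ref{tail}. Proposition \ref{count} shows that $\|u_{\le1}(t)\|_\infty\to0$, and Proposition \ref{long} that $u_{>1}\in\mathcal Y$. So we can choose $T_0\ge R+2^{j_0}$ with
\[
\|u_{\le1}\|_{L^\infty}+\|u_{>1}\|_{\mathcal Y}\le\eps\qquad\text{on }[T_0,\infty)\times\R^2 .
\]
Let $T_j=2^jT_0$. On $I_j=[T_j,T_{j+1})$ we use the parameters
\[
a=a_j=2^{-\theta\max(j,j_0)},\qquad \nu\sim a^{\beta/\delta},\qquad \xi=a^\alpha .
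\]
Since $a\ge T_j^{-\theta}$, we have $\nu T_j\gtrsim T_j^c$ with $c>0$.

Let $m=m_0(|x|/t)$ be a smooth cut-off with values in $[0,1]$, equal to $1$ for $|x|\le2t$ and to $0$ for $|x|\ge3t$. Define $v$ and $w=u-v$ by
\[
\Box v=-mF_a(u),\qquad v[T_0]=u[T_0]-u^0[T_0].
\]
Then $v$ is supported in $|x|\le3t$. We work on an interval $[T_0,T^*]$ on which
\begin{equation}\label{boot2}
\|v_{\le1}(t)\|_\infty\le a/2,
\end{equation}
and improve $a/2$ to $a/8$.

\subsection{The part with small norm}
Put $\tilde w=|w_{\le1}|+|u_{>1}|$, so that $|u|\le a/2+\tilde w$. Then $|F(u)-F_a(u)|\ls\tilde w^p$ and $|\Box w|\ls\tilde w^p+|u^0|^p$. By \eqref{Y} and a continuity argument,
\[
\|w[\cdot]\|_{L^\infty\HH}+\|w\|_{\mathcal Y}+\|\Box w\|_{\mathcal Y_*}+\|F(u)-F_a(u)\|_{L^1L^2}\ls\eps .
\]
The Sobolev and Bernstein inequalities and Corollary \ref{lin} now give
\begin{equation}\label{wfacts}
\begin{gathered}
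\|\tilde w\|_{L^\infty L^r}\ls1,\qquad U_\lambda\ls a+\lambda^\delta,\\
\|w_\mu\|_{S_\mu}+\|\partial w_{\le\mu}\|_{L^\infty L^2}+\|\Box w_{\le\mu}\|_{L^1L^2}\ls\mu^\delta .
\end{gathered}
\end{equation}

\begin{lemma}\label{freeze}
On $I_j\cap[T_0,T^*]$, the quantity $y_\mu=\mu^{1/6}\|P_\mu F_a(u)\|_{X'}$ satisfies $y_\mu\ls a^\beta(\nu/\mu)^{2/3}$ for $\mu\ge\nu/2$.
\end{lemma}
\begin{proof}
Let $k=\lceil p\rceil-2$ and $k'=p-9/4$, so that $C_0<k'<k-1/6$. Put $\omega_\mu=(\xi/\mu)^{k'}\xi^{-C_0}$. By \eqref{beta} and $p>17$,
\begin{equation}\label{room}
(\xi/\nu)^{2/3}\ls a^\beta,\qquad \omega_\nu\ls a^{\frac32\beta k'-\frac32(p+11)}\le a^\beta .
\end{equation}
Apply Lemma \ref{para} with order $k$ for $\lambda\le\nu$, where $U_\lambda\ls a$, and with order $1$ for $\lambda>\nu$. Let $\kappa_{\lambda\mu}$ be $(\mu/\lambda)^{1/6}$ times the resulting factor $\min\{1,(\lambda/\mu)^k\}$ or $\min\{1,\lambda/\mu\}$.

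Let $A$ be a large constant; $A\xi<\nu/2$ if $j_0$ is large. We use Proposition \ref{long} for $\lambda\le A\xi$ and \eqref{smallamp} for $\lambda>A\xi$. For $\mu>A\xi$ this gives
\[
y_\mu\le C_A\omega_\mu+C\sum_{\lambda>A\xi}\kappa_{\lambda\mu}(\xi/\lambda)^{2/3}x_\lambda,\qquad x_\mu\ls1+y_\mu,
\]
where $x_\mu$ is computed on the present interval.

We have $\sum_{\lambda\le\nu}\kappa_{\lambda\mu}\omega_\lambda\ls\omega_\mu$, and $\omega_\lambda\ls1$ for $\lambda>\nu$. Hence $\sum_\lambda\kappa_{\lambda\mu}(1+\omega_\lambda)\ls1+\omega_\mu$. For large $A$ we absorb the sum and obtain $x_\mu\ls1+\omega_\mu$. Inserting this bound once more gives $y_\mu\ls(\xi/\mu)^{2/3}+\omega_\mu$. Now use \eqref{room}.
\end{proof}

\subsection{Conformal energy}
Let $Z$ run over $Z_0=t\partial_t+x\cdot\nabla+1$, the boosts $t\partial_i+x_i\partial_t$ and the rotation $\partial_\vartheta$. Put
\[
Q(g,h)=\tfrac12\sum_Z\int Zg\,Zh\,dx,\qquad K=(t^2+|x|^2)\partial_t+2tx\cdot\nabla .
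\]
The conformal identity (see \cite{gv87}) states that
\[
2\frac d{dt}Q(g,h)=\int\big(\Box g\,(K+t)h+\Box h\,(K+t)g\big)\,dx
\]
if $g$ has bounded support. Let $G_a(z)=\int_0^zF_a$. Since $v=u-w_{\le\nu}-w_{>\nu}$, we obtain on $I_j$
\begin{align*}
&\frac d{dt}\Big[Q(v,v)+2Q(v,w_{\le\nu})+\int(t^2+|x|^2)mG_a(u)\Big]\\
&\quad=\int\big[(Km)G_a+tm(6G_a-uF_a)\big]+\int\Box w_{\le\nu}\,(K+t)v+\int mF_a(u)\,(K+t)w_{>\nu}.
\end{align*}
We estimate the time integrals of the three terms. Write $T=T_j$, and let $\bar Q$ be the supremum of $Q(v,v)$ up to the current time.

The first integrand can be positive only where $|u|>a$ or $u=u^0$. There $G_a(u)\ls a^{p+1-r}(\tilde w^r+|u^0|^r)$. So this term is at most $CT^2a^{2\beta}$.

The second term is $O(Ta^\beta\bar Q^{1/2})$ by \eqref{wfacts}, because $\|(K+t)v\|_2\ls T\bar Q^{1/2}$. The same bound holds for $Q(v,w_{\le\nu})$, since $\|w_{\le\nu}\|_{L^2(|x|\le3t)}\ls T^{1-\delta}\ls T\nu^\delta$.

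In the third term the coefficients vary on the scale $T$. Replacing them by their projections $P_{\le\nu/64}$ changes them by $O(T^2(\nu T)^{-i})$ for every $i$. The resulting error is $O(1)$, since $\|F_a(u)\|_{L^1L^2}\ls T$ and $\nu T\gtrsim T^c$. After this replacement, $w_\mu$ meets only frequencies of $F_a(u)$ comparable to $\mu$. By Lemma \ref{freeze}, \eqref{wfacts} and $\delta<2/3$, the term is
\[
\ls1+T^2\sum_{\mu>\nu}a^\beta(\nu/\mu)^{2/3}\mu^\delta\ls T^2a^{2\beta}.
\]

The potential term is non-negative and decreases when $a$ decreases. Summing over the intervals up to $I_j$ gives
\[
\bar Q\ls T_0^2+\sum_{i\le j}\big(T_i^2a_i^{2\beta}+T_ia_i^\beta\bar Q^{1/2}\big).
\]
As $a_i\le2^{-\theta i}$ and $\theta\beta<1$, we conclude that on $I_j$
\begin{equation}\label{Zv}
\|v\|_2+\sum_Z\|Zv\|_2\ls tB,\qquad B=2^{-\theta\beta j}.
\end{equation}
The bound for $\|v\|_2$ comes from $t\frac d{dt}\|v\|_2^2=2\int v\,Z_0v$.

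\subsection{Pointwise decay and scattering}
The next step is similar to an argument of Wei--Yang \cite{wy}. We know that $\|\nabla v\|_2+\|v\|_{p+1}\ls1$. The one dimensional Sobolev inequalities in the radial and angular variables give
\[
|x||v_\mu(x)|^2\ls\mu\|v_\mu\|_2\big(\|v_\mu\|_2+\|\partial_\vartheta v_\mu\|_2\big)\ls tB .
\]
In $|x|\le3t/4$ we have $t|\partial v|\ls|v|+\sum_Z|Zv|$. For $|x|\le t/2$, Bernstein's inequality and the decay of the kernel of $P_\mu$ therefore give
\[
|v_\mu(x)|\ls\min\{B+(\mu t)^{-1},\ \mu tB\}.
\]
Thus $\|v_\mu\|_\infty\ls B^{1/2}$ for all $\mu$. The frequencies $\mu\le B^{(p+1)/4}$ contribute $O(B^{1/2})$ in total, by the $L^{p+1}$ bound. Hence
\[
\|v_{\le1}(t)\|_\infty\ls(1+j)2^{-\theta\beta j/2},\qquad t\in I_j .
\]
Since $\beta>2$, this is at most $a/8$ for $j\ge j_0$ if $j_0$ is large. For $j<j_0$ we have directly $\|v_{\le1}\|_\infty\le\|u_{\le1}\|_\infty+\|w_{\le1}\|_\infty\le C\eps\le a/8$. The function $v_{\le1}$ is continuous in time with values in $L^\infty$, and $a$ jumps by a factor less than $2$. So \eqref{boot2} holds for all $t\ge T_0$.

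\paragraph{Proof of Theorem \ref{large}} Interpolation with $L^{p+1}$ gives $\|v_{\le1}\|_{2p-2}^{p-1}\ls a^{(p-3)/2}$. This is integrable in time, because $\theta(p-3)>2$. Thus $u=v_{\le1}+w_{\le1}+u_{>1}$ belongs to $L^{p-1}L^{2p-2}([T_0,\infty)\times\R^2)$. We have
\[
\|F(u)\|_{\dot H^{\sigma-1}}\ls\|u\|_{2p-2}^{p-1}\|u\|_r\ls\|u\|_{2p-2}^{p-1}\|u\|_{\dot H^\sigma}.
\]
Gronwall's inequality shows that $F(u)\in L^1\dot H^{\sigma-1}$, so $u$ scatters in $\HH^\sigma$. Theorem \ref{finite}(a) and interpolation complete the proof. \qed

\begin{thebibliography}{99}
\bibitem{bony} J.-M. Bony, Calcul symbolique et propagation des singularit\'es pour les \'equations aux d\'eriv\'ees partielles non lin\'eaires, Ann. Sci. \'Ec. Norm. Sup. 14 (1981).
\bibitem{bour} J. Bourgain, Refinements of Strichartz' inequality and applications to 2D-NLS with critical nonlinearity, Int. Math. Res. Not. (1998).
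\bibitem{ck} M. Christ and A. Kiselev, Maximal functions associated to filtrations, J. Funct. Anal. 179 (2001).
\bibitem{ckstt} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$, Comm. Pure Appl. Math. 57 (2004).
\bibitem{dlts} B. Dodson, Global well-posedness and scattering for the defocusing, $L^2$-critical nonlinear Schr\"odinger equation when $d\ge3$, J. Amer. Math. Soc. 25 (2012).
\bibitem{d3} B. Dodson, Global well-posedness and scattering for the radial, defocusing, cubic nonlinear wave equation, Duke Math. J. 170 (2021).
\bibitem{d35} B. Dodson, Global well-posedness for the radial, defocusing, nonlinear wave equation for $3<p<5$, arXiv:1810.02879.
\bibitem{dlmm} B. Dodson, A. Lawrie, D. Mendelson and J. Murphy, Scattering for defocusing energy subcritical nonlinear wave equations, arXiv:1810.03182.
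\bibitem{gv85} J. Ginibre and G. Velo, The global Cauchy problem for the non linear Klein--Gordon equation, Math. Z. 189 (1985).
\bibitem{gv87} J. Ginibre and G. Velo, Conformal invariance and time decay for non linear wave equations I, II, Ann. Inst. H. Poincar\'e Phys. Th\'eor. 47 (1987).
\bibitem{gv95} J. Ginibre and G. Velo, Generalized Strichartz inequalities for the wave equation, J. Funct. Anal. 133 (1995).
\bibitem{gp} R. Glassey and H. Pecher, Time decay for nonlinear wave equations in two space dimensions, Manuscripta Math. 38 (1982).
\bibitem{kt} M. Keel and T. Tao, Endpoint Strichartz estimates, Amer. J. Math. 120 (1998).
\bibitem{ks} Y. Koh and I. Seo, On weighted $L^2$ estimates for solutions of the wave equation, arXiv:1312.7415.
\bibitem{lsw} L. Li, R. Shen and L. Wei, Energy distribution of solutions to defocusing semi-linear wave equation in two dimensional space, arXiv:2104.13041.
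\bibitem{mor} C. Morawetz, Time decay for the nonlinear Klein--Gordon equation, Proc. Roy. Soc. London Ser. A 306 (1968).
\bibitem{nak} K. Nakanishi, Energy scattering for nonlinear Klein--Gordon and Schr\"odinger equations in spatial dimensions 1 and 2, J. Funct. Anal. 169 (1999).
\bibitem{rv} A. Ruiz and L. Vega, Local regularity of solutions to wave equations with time-dependent potentials, Duke Math. J. 76 (1994).
\bibitem{serre1} D. Serre, Compensated integrability. Applications to the Vlasov--Poisson equation and other models in mathematical physics, arXiv:1803.02641.
\bibitem{serre2} D. Serre, Hard spheres dynamics: weak vs hard collisions, arXiv:2002.09157.
\bibitem{shen} R. Shen, Exterior scattering of non-radial solutions to energy subcritical wave equations, arXiv:2009.13991.
\bibitem{wy} D. Wei and S. Yang, On the global behaviors for defocusing semilinear wave equations in $\R^{1+2}$, arXiv:2003.02399.
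\bibitem{yang} S. Yang, Global behaviors of defocusing semilinear wave equations, arXiv:1908.00606.
\end{thebibliography}
\end{document}
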